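\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\e}{\epsilon}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\UU}{\mathcal U}

\begin{document}

\title[Prevalence and optimal recurrence]{Statistical properties of unimodal maps: prevalence and optimal recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in generic smooth families, and in all non-trivial analytic families, of $S$-unimodal maps, almost every non-regular parameter obeys a Khintchine law. Given a non-increasing sequence $r_n\to0$, the inequality $|f^n(0)|<r_n$ has infinitely many solutions exactly when $\sum r_n=\infty$, and we find their asymptotic number. For every critical order $1<\ell\le 2$ we also prove that, in an arbitrary smooth family, almost every finitely renormalizable transverse parameter is Collet-Eckmann and obeys this law. It follows that the Palis conjecture holds for prevalent families of such maps.
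\end{abstract}

\maketitle

\section{Introduction}

A theorem about typical dynamical systems can be judged on two counts: how much it says about the systems, and how convincing its notion of `typical' is. The Palis conjecture \cite{Pa} asks that, for almost every parameter of a typical family, almost every orbit be described by one of finitely many physical measures, all stable under small noise. For $S$-unimodal maps with a quadratic critical point this was established by Avila and Moreira \cite{AM2}. They showed that, in a residual set of smooth families, almost every parameter is either regular or Collet-Eckmann with subexponential recurrence. We go further on both counts.

\subsection{The quadratic family}

Stochastic quadratic maps have positive measure by Jakobson's theorem \cite{J}. Lyubich \cite{L2,L3}, using a criterion of Martens and Nowicki \cite{MN}, proved that almost every non-regular quadratic map is stochastic. Avila and Moreira \cite{AM1} showed that almost every such map is Collet-Eckmann, and that $|f^n(0)|<n^{-\theta}$ has infinitely many solutions if $\theta<1$ and finitely many if $\theta>1$.

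The best result we know on the borderline is Bylund's \cite{By}. For non-increasing, polynomially bounded rates he obtains infinitely many solutions of $|f^n(0)|<r_n$ provided that
$$\sum \frac{r_n}{\log n}\,\tau^{(\log^* n)^3}=\infty$$
for a certain $\tau\in(0,1)$. This covers $r_n=1/n$, and he leaves $r_n=1/(n\log n)$ open. For a random sequence of points the exact criterion would be $\sum r_n=\infty$.

\subsection{Smooth families}

The results on the quadratic family were carried to analytic families in \cite{ALM,AM2,AM3}. The last of these papers obtains the exponent $1$ for analytic families and removes the negative Schwarzian assumption. Higher even critical orders are treated in \cite{ALS,Cl}. All these proofs use holomorphic methods. Smooth families are then reached by approximation and Baire's theorem, through Tsujii's theorem \cite{T} on the persistence of the Collet-Eckmann condition.

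This route gives no information on any particular smooth family. It also leaves open whether the residual set is large in a probabilistic sense, and it does not apply to non-integer critical orders.

Gao and Shen \cite{GS} proved by real methods that summability along the critical orbit, together with transversality, almost surely implies the Collet-Eckmann condition and polynomial recurrence with every exponent above $1$. What has been missing is a real proof that summability is typical.

\subsection{Results and outline of the proof}

In \S\ref{sum} we give such a proof for finitely renormalizable maps of order $1<\ell\le2$. The input is the decay of geometry in the principal nest \cite{L1,GSS,Sh1}. The series defining transversality may diverge for these maps, and its terms may cancel. We show that each cascade of central returns multiplies its partial sum by a positive factor, up to summable relative errors. This defines a transversality functional for every finitely renormalizable map without non-repelling orbits. It also lets us exclude very close central returns by a Borel-Cantelli argument. That exclusion is modelled on \cite{L2}, and the use of perturbations supported near the critical point comes from \cite{Ko,ALM}.

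In \S\ref{rec} we prove the exact recurrence law. On a small parameter interval, and for a definite proportion of the time already elapsed, the critical orbits are shadowed by orbits of a single map. A martingale argument joins these time intervals. Related comparisons of phase and parameter appear in \cite{AM4,Sc,AP}, and the treatment of short returns follows a standard pattern, as in \cite{Co}. The main theorems are deduced in \S\ref{end}.

\section{General definitions}

\subsection{Notation}

We write $I=[-1,1]$, $B^d$ for the closed unit ball of $\mathbb R^d$, and $|A|$ for Lebesgue measure. The letters $C$ and $c$ stand for large and small positive constants. Fix $1<\ell\le2$.

An {\bf $S$-unimodal map} is an even map $f:I\to I$ with $f(-1)=-1$, which is $C^3$ with negative Schwarzian derivative away from $0$, and satisfies
$$Df(x)=-\sgn(x)|x|^{\ell-1}e(x),\qquad e>0 \text{ Lipschitz}.$$
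As in \cite{AM2}, we require $Df(-1)\ge1$, with $D^2f(-1)<0$ in case of equality. We put
$$c_n=f^n(0),\qquad D_n=Df^{n-1}(c_1).$$

For an even function $a$, let $f_{[a]}(x)=-1+a(1)-|x|^\ell a(x)$. For $3\le r\le\infty$, let $\UU^r$ be the open set of even $a\in C^r(I)$ for which $f=f_{[a]}$ is $S$-unimodal, $f(0)<1$ and $Df(-1)>1$.

We consider two kinds of families $f_p$, $p\in B^d$, of $S$-unimodal maps. A family is {\bf admissible} if $f_p=f_{[a_p]}$ with $a_p(x)$ of class $C^3$ in $(p,x)$. A {\bf $C^r$ family}, $r\geq 3$, or an {\bf analytic family} is one with $\ell=2$ and $f_p(x)$ of that class in $(p,x)$. These are the families of \cite{AM2}. Every $C^5$ family is admissible.

\subsection{More on unimodal maps}

We use freely the basic theory in \cite{MvS}. A map is {\bf regular} if it has a hyperbolic periodic attractor. An analytic family is {\bf non-trivial} if it has a regular parameter. A map is {\bf summable} if $\sum|D_n|^{-1}<\infty$, and {\bf Collet-Eckmann} (CE) if $|D_n|$ grows exponentially. It has {\bf subexponential recurrence} (SE) if $\frac1n\log|c_n|\to0$.

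A CE map has a unique absolutely continuous invariant probability $\mu_f$. If it is also SE, Lemma \ref{phase} shows that the limit
$$\varrho_f(0)=\lim_{r\to0}\frac{\mu_f(-r,r)}{2r}$$
exists and is positive and finite.

A {\bf rate} is a non-increasing sequence $r_n>0$ tending to $0$. A map which is CE and SE satisfies the {\bf Khintchine law} for the rate $(r_n)$ if:
\begin{itemize}
\item when $\sum r_n<\infty$, we have $|c_n|<r_n$ for only finitely many $n$;
\item when $\sum r_n=\infty$, we have
$$\lim_{N\to\infty}\frac{\#\{1\le n\le N:\ |c_n|<r_n\}}{r_1+\dots+r_N}=2\varrho_f(0).$$
\end{itemize}

\subsection{Transversality}\label{trans}

Tangent vectors to our families are even functions $v$ with
$$\|v\|=\sup|v|+\sup_{|x|\ne|y|}\frac{|v(x)-v(y)|}{\big||x|^\ell-|y|^\ell\big|}<\infty.$$
If $f$ is summable, Tsujii's functional is
\begin{equation}\label{nu}
\nu_f(v)=\sum_{j\ge0}\frac{v(c_j)}{D_{j+1}}.
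\end{equation}
It does not vanish on a narrow bump function centered at $0$.

Suppose now that $f=f_{[a]}$ is finitely renormalizable and has only repelling periodic orbits, but is not summable. By Ma\~n\'e's theorem its critical point is recurrent. Proposition \ref{functional} shows that the partial sums of \eqref{nu}, taken at the return times of the principal nest and suitably normalized, converge to a non-zero bounded functional. We call it $\nu_f$ as well. It is defined up to a constant factor.

A parameter $p$ is {\bf transverse} if $f_p$ is finitely renormalizable, has only repelling periodic orbits, and $\nu_{f_p}(\partial f_p/\partial p_i)\ne0$ for some $i$.

\subsection{Prevalence}

Following \cite{HSY}, a Borel subset of a Banach or Fr\'echet space is {\bf shy} if some compactly supported probability measure vanishes on all its translates. The complement of a shy set is {\bf prevalent}. We will always use the same measure $\mathfrak m$, the law of
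$$\sum_{n\ge0}2^{-n^2}\xi_nx^{2n},$$
where the $\xi_n$ are independent and uniformly distributed in $[-1,1]$.

\section{Statement of the results}

\subsection{Typical behavior in families of $S$-unimodal maps}

The first result makes no genericity assumption.

\begin{ThmA}
Let $1<\ell\le2$, and fix an admissible family and a rate. Then almost every transverse parameter is CE and SE, and satisfies the Khintchine law.
\end{ThmA}

Since $\nu_f$ is never the zero functional, a random perturbation is transverse. This leads to the second result.

\begin{ThmB}
Let $1<\ell\le2$ and $3\le r\le\infty$, and fix a rate. For every $a\in\UU^r$ outside a shy set, the map $f_{[a]}$ is of one of the following types:
\begin{enumerate}
\item regular;
\item CE and SE, satisfying the Khintchine law;
\item infinitely renormalizable.
\end{enumerate}
Moreover, given any continuous family $p\mapsto a_p\in\UU^r$, for $\mathfrak m$-almost every $a$ the same trichotomy holds for $a_p+a$ at almost every $p$ with $a_p+a\in\UU^r$. In particular it holds almost everywhere in prevalent families.
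\end{ThmB}

In the setting of \cite{AM2} the third alternative is known to be negligible. We obtain the optimal form of Theorems A and C of that paper.

\begin{ThmC}
Let $\ell=2$. Consider a non-trivial analytic family, or a family in a suitable residual set of $d$-parameter $C^r$ families, $r=3,4,\dots,\infty$. Then for every rate, almost every non-regular parameter is CE and SE, and satisfies the Khintchine law.
\end{ThmC}

For instance, almost every non-regular quadratic map has
$$\#\{n\le N:|c_n|<1/n\}\sim2\varrho_f(0)\log N,\qquad \liminf_{n\to\infty} n\log n\,|c_n|=0,$$
while $n(\log n)^{1+\delta}|c_n|\to\infty$ for every $\delta>0$. This settles the case left open in \cite{By}.

\begin{rem}
One would like to delete alternative (3) from Theorem B, at least for $\ell=2$. We do not prove this. Our estimates need small scaling factors, and these may be absent for infinitely renormalizable maps (see \cite{dFMP} for bounded combinatorics). For the same reason the method of \S\ref{sum} does not cover $\ell>2$ or several critical points. We also keep the negative Schwarzian assumption throughout.
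\end{rem}

\subsection{Ergodic consequences}

Each of the three types in Theorem B has a unique physical measure, whose basin has full measure and which is stochastically stable. So Theorem B gives the Palis conjecture for prevalent families. As far as we know, for $\ell<2$ the conjecture was not known in any sense of `typical'.

For type (1) these properties are classical. For type (2) see \cite{MvS,BV,Sh2}. For type (3), almost every orbit converges to a uniquely ergodic Cantor set \cite{MvS}. Its stability, in the weak$^*$ sense, can be seen as follows.

Add independent noise, uniform in $[-\e,\e]$, on a trapping neighborhood of $[c_2,c_1]$. Each cycle of renormalization intervals contains a compact set which is mapped into its own interior and has an open and dense basin. For small $\e$ this set is absorbing and can be reached from every point, so it carries every stationary measure. Hence every limit of stationary measures is an invariant measure on the Cantor set, and there is only one.

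\section{Summability in admissible families}\label{sum}

This section proves the following.

\begin{thm}\label{summable}
In a one-parameter admissible family, almost every transverse parameter is summable.
\end{thm}

Until \S\ref{exclusion}, $f=f_{[a]}$ is finitely renormalizable, with only repelling periodic orbits and a recurrent critical point. Constants depend only on $f$.

\subsection{The principal nest}

For $J=(\alpha,\beta)$, let $\rho_J(x)=(x-\alpha)^{-1}+(\beta-x)^{-1}$ be its hyperbolic metric. An interval $U\subset J$ is {\bf $\e$-deep} in $J$ if $|U|\le\e\dist(U,\partial J)$. In that case $\rho_U\ge\e^{-1}\rho_J$ on $U$.

Let $f^n:J\to J'$ be a diffeomorphism with inverse $\psi$. Negative Schwarzian derivative has two standard consequences.
\begin{itemize}
\item The map $f^n$ does not contract the hyperbolic metrics. Hence, for $\e\le1$, $\psi$ takes $\e$-deep intervals to $C\e$-deep intervals.
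\item The function $|D\psi|^{-1/2}$ is concave. Hence $|D^2\psi/D\psi|\le2/\dist(\cdot,\partial J')$, which is the Koebe principle.
\end{itemize}

A symmetric open interval $T$ is {\bf nice} if the forward orbit of $\partial T$ avoids $T$. The components of the set of points whose orbit meets $T$ are its {\bf landing domains}. Each is mapped diffeomorphically onto $T$ by the first landing map. The components of the domain of the first return map $R_T$ are the {\bf return domains}. The one containing $0$ is denoted $T^1$, and $T^{j+1}=(T^j)^1$, $T^0=T$. A pullback of $T$ that contains $0$ lies in $T^1$. So the pullback of $T$ along an orbit segment avoiding $T^1$ is diffeomorphic.

Let $I_1$ be the symmetric interval bounded by the orientation reversing fixed point of the last renormalization of $f$, and let $I_{n+1}=I_n^1$. The return times of $0$ to the $I_n$ are the {\bf principal times}. Let $n_1<n_2<\cdots$ be the non-central levels, that is, those with $R_{I_n}(0)\notin I_{n+1}$. Put
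$$\hat T_k=I_{n_k+1},\qquad T_k=I_{n_k+2},\qquad \e_k=|T_k|/|\hat T_k|.$$

\begin{thm}[Shen \cite{Sh1}]\label{decay}
For $1<\ell\le2$ there are $C>0$ and $\theta<1$ with $\e_k\le C\theta^k$.
\end{thm}

Let $s_k$ be the return time of $0$ to $T_k$. Principal times increase only at non-central levels, so at most $k+2$ of them are $\le s_k$.

Call a nice interval $T$ {\bf $\e$-good} if every landing domain $V$ meeting $f(T)$ satisfies $|V|\le\e\dist(V,f(\partial T))$, and its landing map $\Phi$ has distortion at most $C$. Since $\ell\le2$, for small $\e$ this implies:
\begin{equation}\label{good}
\text{return domains are $C\e^{1/2}$-deep in $T$,}\qquad |D\Phi|\ge c\e^{-1}|T|^{1-\ell}.
\end{equation}
The landing maps of $T_k$ extend diffeomorphically onto $\hat T_k$. The extended domains omit $f(\partial T_k)$, whose orbit never enters $\hat T_k$. So $T_k$ is $C\e_k$-good, and its landing maps have distortion $1+O(\e_k)$.

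\subsection{Sums along return orbits}

Let $T'\subset T$ be nice intervals and let $x\in T'$ return to $T'$. Put $x_i=R_T^i(x)$, and let $q\ge1$ be minimal with $x_q\in T'$. If $x_i=f^m(x)$, put
$$w_i=Df^m(f(x)),\qquad W_i=Df^{m-1}(f(x))\quad(i\geq1).$$
Thus $w_0=1$ and $w_i=W_iDf(x_i)$.

\begin{lemma}\label{simple}
Let $T$ be $\e$-good with $\e$ small. Assume that $T^1\subset T'\subset T$ and that $\partial T'$ never returns to $T$. Then $\sum_{0<i<q}|w_i|^{-1}\le C\e^{1/2}$.
\end{lemma}

\begin{proof}
We show by induction that $|w_i|^{-1}\le(C\e^{1/2})^i$. By \eqref{good},
\begin{equation}\label{far}
|x_i|\ge|T|/4\quad\Longrightarrow\quad|w_i|\ge c\e^{-1}|w_{i-1}|.
\end{equation}
So assume $|x_i|<|T|/4$. Let $U\subset T'$ be the return domain containing $x$, and let $V$ be the landing domain containing $f(U)$. One endpoint of $V$ is an endpoint of $f(U)$. Hence
$$\rho_V(f(x))\ge|f(U)|^{-1}\ge c\e^{-1/2}|T'|^{1-\ell}|T|^{-1}.$$
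The points $x_1,\dots,x_{i-1}$ lie in non-central return domains, where $R_T$ expands $\rho_T$ by at least $c\e^{-1/2}$. As $\rho_T(x_i)\le8/|T|$, we get $|W_i|\ge(c\e^{-1/2})^i|T'|^{1-\ell}$. Finally $|Df(x_i)|\ge c|T'|^{\ell-1}$.
\end{proof}

Now take $T=T_k$ and $T'=T_{k+1}$, and let $L=n_{k+1}-n_k-1$. Then $\hat T_{k+1}=T^L$ and $T'=T^{L+1}$. If $L\ge1$, then $R_T(0)\in T^{L-1}\setminus T^L$. With $L^*=\max(L,1)$, we have $q\ge L^*$ and $x_i\in T^1$ for $i<L^*$. Define
$$\sigma_k=\sum_{i<L^*}\frac1{w_i}\qquad\text{evaluated at }x=0.$$
Call $k$ {\bf exceptional} if $L\ge2$ and $|R_T(0)|\le\e_k^{1/4}|T^1|$.

\begin{prop}\label{cascade}
There is an exponentially decreasing sequence $\eta_k$ such that, for large $k$ and all $x\in T_{k+1}$ returning to $T_{k+1}$,
$$\sigma_k\ge c,\qquad\sum_{i<L^*}|w_i|^{-1}\le C\sigma_k,\qquad\sum_{L^*\le i<q}|w_i|^{-1}\le\eta_k\sigma_k.$$
If $k$ is not exceptional, then $\sum_{0<i<q}|w_i|^{-1}\le\eta_k$.
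\end{prop}

\begin{proof}
For $L=0$ this is Lemma \ref{simple}. Let $L\ge1$ and $\e=\e_k$. Write $g=R_T|T^1=\Phi\circ f$. Let $\Gamma$ be the component of $g^{-L}(T\setminus\overline{T^1})$ containing $0$. The orbit of $\partial\Gamma$ never returns to $T^L$, so $\Gamma$ is nice and $T^{L+1}\subset\Gamma\subset T^L$. We pass from $T$ to $\Gamma$ and then from $\Gamma$ to $T^{L+1}$.

\smallskip
{\it Step 1: the central branch.} In this step we use a coordinate $\pm x/\zeta$, with $\zeta^{1-\ell}$ comparable to $|D\Phi|$, in which
\begin{equation}\label{model}
Dg(x)=-(\ell+o(1))\sgn(x)|x|^{\ell-1},\qquad \frac{D^2g(x)}{Dg(x)}=\frac{\ell-1+o(1)}x
\end{equation}
on $T^1$. Here $o(1)\to0$ as $k\to\infty$. Both formulas follow from the Koebe principle. For the second, note that $\Phi$ contributes at most $C|Dg(x)|/|\hat T_k|\le C\e/|x|$.

Write $T^L=(-b,b)$ and $\Gamma=(-\gamma,\gamma)$. For $x\in\Gamma$ and $0<i<L$ we have $|x_i|\ge b$, and
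$$w_i=Dg^i(x_1)\frac{D\Phi(f(x))}{D\Phi(f(x_i))}=(1+o(1))Dg^i(x_1).$$
We claim that $\sigma_k\ge c$, that $\sum_{i<L}|w_i|^{-1}\le C\sigma_k$ for all $x\in\Gamma$, and that
\begin{equation}\label{run}
y,g(y),\dots,g^{u-1}(y)\in T^1\setminus\Gamma\quad\Longrightarrow\quad\sum_{i=1}^u|Dg^i(y)|^{-1}\le C\sigma_k\gamma^{1-\ell}.
\end{equation}

Suppose first that $g(0)<-b$. As long as the orbit of $y\in T^1$ stays in $T^1$, we have $g^i(y)\le g^i(0)<0$. By \eqref{model}, $|Dg|$ increases with $|x|$, so $Dg^i(g(y))\ge Dg^i(g(0))>0$. In particular all terms of $\sigma_k$ are positive. The three claims follow, using $|Dg(y)|\ge c\gamma^{\ell-1}$ for the last one.

Suppose next that $g(0)>b$. Then $g$ has a fixed point $-z\in(-b,0)$. Since $(1+o(1))z^\ell=g(0)+z\ge2z$, we have $z^{\ell-1}\ge2-o(1)$. Consequently
$$|Dg(x)|\ge2\ell-o(1)\ \text{ for }|x|\ge z,\qquad|Dg(x)|\ge\ell-o(1)\ \text{ for }|x|\ge z/2.$$
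Thus $\sum_{0<i<L}|w_i|^{-1}\le(2\ell-1)^{-1}+o(1)$. This bound is less than $1$, which gives the first two claims.

For \eqref{run}, use the metric $\omega(x)=(z^\ell-|x|^\ell)^{1/\ell-1}$ on $(-z,z)$. If both $x$ and $x'=g(x)$ lie in $(-z,z)$, then \eqref{model} gives
$$z+x'=(1+o(1))(z^\ell-|x|^\ell),\qquad z-x'\le(1+o(1))|x|^\ell.$$
Therefore, as $\ell\le2$ and $z\ge1$,
$$|Dg(x)|\frac{\omega(x')}{\omega(x)}\ge(\ell-o(1))\Big(\frac{z^2-x'^2}{z^\ell-|x'|^\ell}\Big)^{1-1/\ell}\ge\ell-o(1).$$
Put $\lambda=(1+\ell)/2$. An orbit of $g$ cannot re-enter $(-z,z)$ after leaving it. So $|g^i(y)|<z/2$ implies $|Dg^i(y)|\ge c\lambda^i$, and hence $|Dg^{i+1}(y)|\ge c\lambda^i\gamma^{\ell-1}$. If instead $|g^i(y)|\ge z/2$, then $|Dg^{i+1}(y)|\ge\lambda|Dg^i(y)|$. By induction $|Dg^{i+1}(y)|\ge c\lambda^i\gamma^{\ell-1}$ for all $i<u$, which proves \eqref{run}.

In this second case we also have
\begin{equation}\label{space}
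g(0)\ge(1+c)\gamma.
\end{equation}
This is clear if $\gamma<b/2$. Otherwise it follows from $g(0)-b=(1+o(1))\gamma^\ell$.

Finally, let $L\ge2$ with $k$ not exceptional, and write $T^1=(-b_1,b_1)$. Since $g(0)\in T^1$, the number $b_1^{\ell-1}$ is comparable to $|T|/|T^1|\ge c\e^{-1/2}$. So $b_1\ge c\e^{-1/2}$ and $|g(0)|\ge c\e^{-1/4}$. For $0<i<L$ we have $|x_i|\ge|g(0)|$ in the first case, and $|x_i|^\ell\ge b^\ell\ge c\,g(0)$ in the second. Hence
\begin{equation}\label{nonexc}
\sum_{0<i<L}|w_i|^{-1}\le C\e^{(\ell-1)/8}.
\end{equation}

\smallskip
{\it Step 2: from $T$ to $\Gamma$.} We return to the original coordinate. In Steps 2 and 3, $x\in\Gamma$ and $x_q$ is its first return to $\Gamma$. We show that
\begin{equation}\label{rest}
\sum_{L\le i<q}|w_i|^{-1}\le C\e^{1/2}\sigma_k.
\end{equation}
Call $x_i$ {\it outer} if $x_i\notin T^1$. The first outer point is $x_L$. Let $V^*$ be the pullback of $T$ from $x_{L+1}$ to $f(x)$. It is diffeomorphic and omits $f(\partial\Gamma)$, so $\rho_{V^*}(f(x))\ge c|\Gamma|^{-\ell}$.

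Cut the orbit $x_{L+1},\dots,x_q$ into blocks, each ending just after an outer point. A pullback by $g$ of a non-central return domain can contain $0$ only if it lies in $\Gamma$. Hence the pullback of $T$ along a complete block is diffeomorphic. It lies in a return domain, so the block expands $\rho_T$ by at least $c\e^{-1/2}$.

Let $x_{j-1}$ be the $n$-th outer point, and suppose that $j<q$ and $|x_j|<|T|/4$. We obtain
$$|W_j|\ge c(c\e^{-1/2})^{n-1}|T||\Gamma|^{-\ell}.$$
If $x_j\in T^1$, consider the maximal string $x_j,x_{j+1},\dots$ in $T^1\setminus\Gamma$. Along it, $w_{j+i}=W_jDg^{i+1}(x_j)/D\Phi(f(x_{j+i}))$. By \eqref{run}, its contribution to \eqref{rest} is at most
$$\frac{C\sigma_k}{|W_j||\Gamma|^{\ell-1}}\le\sigma_k(C\e^{1/2})^n,$$
where we used $|\Gamma|\le|T^1|\le C\e^{1/2}|T|$. If $x_j$ is outer, the same bound holds for $|w_j|^{-1}$.

The remaining terms come from outer points $x_i$ with $|x_i|\ge|T|/4$ or $x_{i-1}\in T^1$. Each is at most $C\e^{1/2}$ times the preceding term. If $|x_i|\ge|T|/4$, this is \eqref{far}. Otherwise $|g(T^1)|\ge|T|/4$, so $|D\Phi|\ge c|T||T^1|^{-\ell}$, and
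$$|w_i/w_{i-1}|=|D\Phi||Df(x_i)|\ge c|T|/|T^1|\ge c\e^{-1/2}.$$
Together with Step 1, this proves \eqref{rest}.

\smallskip
{\it Step 3: $\Gamma$ is $C\e^{1/2}$-good.} Let $V$ be the landing domain of $\Gamma$ containing $f(x)$. Its image at $x_{L+1}$ lies in a return domain of $T$. So $V$ is $C\e^{1/2}$-deep in $V^*$, which omits $f(\partial\Gamma)$.

It remains to bound the distortion on $V$. If $x_{q-1}$ is outer, the landing map extends diffeomorphically onto $T$, by Step 2. Otherwise $g(x_{q-1})\in\Gamma$, so we are in the second case of Step 1. Let $Y$ be the symmetric open interval with endpoint $g(0)$. Its pullback to $x_{q-1}$ omits $0$ and lies in $T^L$. The earlier part of the orbit of $f(x)$ avoids $T^{L+1}$. So the landing map extends diffeomorphically onto $Y$, and \eqref{space} gives the bound.

\smallskip
{\it Step 4: conclusion.} Split the orbit of $x\in T^{L+1}$ at its visits to $\Gamma$. The numbers $w_i$ are multiplicative under this splitting. By Lemma \ref{simple} for the pair $T^{L+1}\subset\Gamma$, the sum of $|w_i|^{-1}$ over the intermediate visits to $\Gamma$ is at most $C\e^{1/4}$. Combining this with Step 1 and \eqref{rest}, the terms with $i\ge L$ add up to at most $C\e^{1/4}\sigma_k$. The last assertion follows from \eqref{nonexc}, and Theorem \ref{decay} provides $\eta_k$.
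\end{proof}

Fix $C_1\ge1$ such that $\sum_{i<q}|w_i|^{-1}\le C_1\sigma_k$ in Proposition \ref{cascade}.

\subsection{The transversality functional}

Let $f_t$ be an admissible family with $f_0=f$, and let $v=\partial_tf_t|_{t=0}$. If $x\in T_k$ first returns to $T_k$ at time $s$, put
$$\tau_k(x)=\sum_{j<s}\frac{v(f^j(x))}{Df^j(f(x))}.$$
By the chain rule,
\begin{equation}\label{chain}
\tau_{k+1}(x)=\sum_{i<q}\frac{\tau_k(x_i)}{w_i}.
\end{equation}

We say that $H_k(B,\delta)$ holds if the following is true. Let $V$ be any landing domain of $T_k$ meeting $f(T_k)$, and let $\Phi=f^{s-1}$ be its landing map, extended onto $\hat T_k$. Whenever $f(x),f(x')\in V$ and $|t|B\le|V|$:
\begin{itemize}
\item[(a)] $|\tau_k(x)|\le B$;
\item[(b)] $f_t^s(x)=\Phi(f(x)+t\tau_k(x,t))$, where $\tau_k(x,0)=\tau_k(x)$ and
$$|\tau_k(x,t)-\tau_k(x')|\le\delta B\,\frac{|f(x)-f(x')|+|t|B}{|V|};$$
\item[(c)] $|f_t^j(x)|\ge|T_k|/4$ for $0<j<s$.
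\end{itemize}
We also allow a {\it trivial level}, with $T=V=I$, $s=1$ and $\tau=v$. It satisfies these conditions with $\delta=1$ when $B$ is large.

\begin{lemma}\label{compose}
Let $k$ be large. Suppose that $H_k(B,1)$ holds, and that $B'$ satisfies $B\sum_{i<q}|w_i|^{-1}\le C_1B'$ for all returns to $T_{k+1}$. Then parts (b) and (c) of $H_{k+1}(B',C\e_{k+1})$ hold. The same is true if level $k$ is replaced by the trivial level.
\end{lemma}

\begin{proof}
Let $\e=\e_{k+1}$. Take $V',x,x',t$ as in the statement of $H_{k+1}(B',\cdot)$, and put
$$d=\frac{|f(x)-f(x')|+|t|B'}{|V'|}\le2.$$
Let $x_i'$ and $w_i$ refer to the orbit of $x'$. Let $G_i$ be the iterate of $f$ taking $f(x')$ to $f(x_i')$, and let $V_i$ be the landing domain of $T_k$ containing $f(x_i')$.

The pullback of $\hat T_{k+1}$ along this orbit is diffeomorphic. At $f(x_i')$ it lies in $V_i$, because $\hat T_{k+1}\subset T_k$. Let $Z$ be the $5C_1d|V'|$-neighborhood of $f(x')$. The Koebe principle gives
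\begin{equation}\label{koebe}
|DG_i/w_i-1|\le C\e d\ \text{ on }Z,\qquad G_i(Z)\subset V_i,\qquad|w_i||V'|\le C\e|V_i|.
\end{equation}
In particular $|t|B\le C_1|w_i||t|B'\le C\e d|V_i|$.

Let $\tilde x_i$ be the point of the $f_t$-orbit of $x$ at the time of $x_i'$. We construct $z_0=f(x),z_1,\dots,z_q\in Z$ with $G_i(z_i)=f(\tilde x_i)$ for $i<q$. Given $z_i$, hypothesis (b) applies to $\tilde x_i$, and \eqref{koebe} yields
$$|\tau_k(\tilde x_i,t)-\tau_k(x_i')|\le C\e dB.$$
Define $z_{i+1}$ by $G_i(z_{i+1})=G_i(z_i)+t\tau_k(\tilde x_i,t)$. Then
$$z_{i+1}-z_i=t\Big(\frac{\tau_k(x_i')}{w_i}+O\Big(\frac{\e dB}{|w_i|}\Big)\Big).$$
The total displacement is at most $2C_1|t|B'$, so the construction stays in $Z$. By (b) at level $k$, the iterate of $f$ taking $f(x')$ to $x'_{i+1}$ takes $z_{i+1}$ to $\tilde x_{i+1}$. This continues the induction.

Thus $t\tau_{k+1}(x,t)=z_q-z_0$. Summing the increments and using \eqref{chain} gives (b). For $t=0$ the same estimate follows from \eqref{chain} directly.

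For $0<i<q$, the pullback of $\hat T_{k+1}$ at $x_i'$ omits $0$. So $|\tilde x_i-x_i'|\le C\e|x_i'|$, where $|x_i'|\ge|T_{k+1}|/2$. This gives (c) at the times of the $x_i'$. At all other times it follows from (c) at level $k$.
\end{proof}

If only $t=0$ is considered, the lemma makes sense for any $v$ with $\|v\|<\infty$, and the proof is unchanged. We enlarge $\eta_k$ so that it dominates the constant $C\e_k$ given by the lemma.

\begin{prop}\label{functional}
Let $k_0$ be large and put $P_k=\sigma_{k_0}\cdots\sigma_{k-1}$.
\begin{enumerate}
\item For every admissible family through $f$ there is $B$ such that $H_k(BP_k,\eta_k)$ holds for all $k\ge k_0$.
\item The limit $\nu_f(v)=\lim\tau_k(0)/P_k$ exists and satisfies $|\nu_f(v)|\le C\|v\|$.
\item $\nu_f(v)\ne0$ for some even $C^\infty$ function $v$ which equals $1$ near $0$ and vanishes near $\pm1$.
\end{enumerate}
\end{prop}

\begin{proof}
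By Ma\~n\'e's theorem, the sums $\sum|w_i|^{-1}$ from the trivial level to level $k_0$ are bounded. So Lemma \ref{compose} gives $H_{k_0}(B,\eta_{k_0})$ for large $B$. We take $B$ so large that $|\tau_{k_0}(0)|\le B/(4C_1)$. If only $t=0$ is considered, we can take $B=C\|v\|$.

Put $B_k=BP_k$ and assume $H_k(B_k,\eta_k)$. For $i<L^*$ the point $x_i$ lies in the central domain, so $|\tau_k(x_i)-\tau_k(0)|\le\eta_kB_k$. By \eqref{chain} and Proposition \ref{cascade},
$$\tau_{k+1}(x)=\tau_k(0)\sum_{i<L^*}\frac1{w_i}+O(\eta_kB_{k+1}).$$
Therefore
\begin{equation}\label{cone}
\Big|\frac{\tau_{k+1}(0)}{B_{k+1}}-\frac{\tau_k(0)}{B_k}\Big|\le C\eta_k,\qquad
\frac{|\tau_{k+1}(x)|}{B_{k+1}}\le C_1\frac{|\tau_k(0)|}{B_k}+C\eta_k.
\end{equation}
Since $\sum_{k\ge k_0}\eta_k$ is small, the first inequality keeps $|\tau_k(0)|/B_k$ below $1/(2C_1)$. The second then gives (a) at level $k+1$, and Lemma \ref{compose} gives (b) and (c). This proves (1). Statement (2) follows from \eqref{cone}.

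For (3), take $k_1$ large and a bump function $0\le v\le1$ supported in $T_{k_1}$, equal to $1$ near $0$, with
$$|v(x)-v(x')|\le C|f(x)-f(x')|/|f(T_{k_1})|.$$
Then $\tau_{k_1}=v$. As $T_{k_1}$ is $C\e_{k_1}$-good, the induction for $t=0$ can be started at level $k_1$ with $B_{k_1}=4C_1$. By \eqref{cone}, $\tau_k(0)/B_k$ converges to $1/(4C_1)+O(\sum_{k\ge k_1}\eta_k)$, which is not zero.
\end{proof}

\subsection{Proof of Theorem \ref{summable}}\label{exclusion}

Let $A_k$ be the supremum of $\sum_{j<s}|Df^j(f(x))|^{-1}$ over first returns $f^s(x)$ to $T_k$. It is finite by Ma\~n\'e's theorem. If $k$ is large and not exceptional, then $A_{k+1}\le(1+\eta_k)A_k$. So a map which is not summable has infinitely many exceptional levels.

Let $E$ be a set of transverse, non-summable interior parameters. After a countable decomposition we may assume that on $E$ the constants in Theorem \ref{decay} are uniform and the first principal time is at most $N_0$. We must show that $|E|=0$.

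\smallskip
{\it Windows.} Let $t_0\in E$ and let $k$ be a large exceptional level of $f=f_{t_0}$, with $s=s_k>N_0$. Write $T=T_k$ and $g=f^s|T^1=\Phi\circ f$. With $\kappa=10^{-4}$, put
$$h=\frac{\kappa|T^1|}{|D\Phi(c_1)\tau_k(0)|},\qquad J=[t_0-h,t_0+h].$$
We call $J$ a {\bf window}, with base $t_0$, time $s$ and level $k$. We write $100J$ for the concentric interval of radius $100h$.

By transversality, $|\tau_k(0)|$ is comparable to $BP_k$. Since $|T^1|/|T|\to0$, Proposition \ref{functional}(1) applies to all $t\in100J$ when $k$ is large. It gives, for such $t$,
\begin{gather}
f_t^s(0)-f^s(0)=(1+o(1))D\Phi(c_1)\tau_k(0)(t-t_0),\label{W1}\\
|f_t^j(0)|\ge|T|/4\quad(0<j<s),\label{W2}
\end{gather}
and $|f_t^s-g|\le C|T^1|$ on $T^1$. With $r=200\kappa|T^1|$, these estimates and \eqref{model} imply
\begin{equation}\label{W3}
|f_t^s(0)|\le r,\qquad f_t^s([-r,r])\subset(-|T|/4,|T|/4).
\end{equation}
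Only levels large enough for all these estimates to hold are used to define windows.

As $k$ is exceptional, \eqref{W1} shows that $t\mapsto f_t^s(0)$ has a zero in $J$. It also shows that all its zeros in $100J$ are within $C\e_k^{1/4}h$ of $t_0$, where $C$ is an absolute constant.

We claim that $s$ is a principal time of $f_t$ for every $t\in E\cap100J$. Let $I_n(t)$ be the last interval of the principal nest of $f_t$ visited by the critical orbit at a time in $(0,s)$. It exists because $s>N_0$. By \eqref{W2} it contains $(-|T|/4,|T|/4)$. By \eqref{W3} every point of $[-r,r]$ returns to it, so $[-r,r]\subset I_{n+1}(t)$. Hence $s$ is the first return time of $0$ to $I_{n+1}(t)$.

\smallskip
{\it Chains.} Write $J\succ J'$ if the two windows intersect and $J'$ has the larger time. In that case \eqref{W2} shows that $100J'$ does not contain the zero found in $J$. So $|J'|\le|J|/49$.

It follows that in a chain $J_1\succ\dots\succ J_N$ the base of $J_N$ belongs to every $100J_i$. It therefore has $N$ distinct principal times not exceeding the time of $J_N$. So $J_N$ has level at least $N-2$.

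Let the {\it rank} of a window be the maximal length of a chain ending with it. Let $E_N$ be the set of bases of windows of rank $N$. Each point of $E$ is the base of windows of arbitrarily large rank, so $E\subset\limsup E_N$.

Two intersecting windows of the same rank have the same time. By Vitali's lemma, choose disjoint windows of rank $N$ such that every window $J'$ of rank $N$ meets a chosen window $J$ with $|J'|\le2|J|$. If $s$ is their common time, the zero of $f_t^s(0)$ in $J'$ lies in $100J$. Hence the bases of $J$ and $J'$ are within $C\theta^{N/4}|J|$ of each other.

The outer measure of $E_N$ is thus at most $C\theta^{N/4}$. The Borel-Cantelli lemma gives $|E|=0$.\qed

\section{Recurrence of the critical orbit}\label{rec}

\begin{thm}\label{khin}
Fix a rate and a one-parameter family which is admissible or $C^3$. Then almost every transverse parameter which is CE and SE satisfies the Khintchine law.
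\end{thm}

\subsection{Estimates in the phase space}

Let $f$ be CE and SE. It is finitely renormalizable. Let $\pi$ be the period of its last renormalization, let $X$ be the interval bounded by $c_\pi$ and $c_{2\pi}$, and let $g=f^\pi|X$. The map $g$ is topologically exact and $0$ is interior to $X$. Let $\mu=\pi\mu_f|X$, with density $\varrho$, and let $\PP$ be the transfer operator of $g$ with respect to Lebesgue measure.

We use three known facts. There are $K>0$, $\lambda>1$ and $0<\gamma\le 1$ such that:
\begin{itemize}
\item[(P1)] $|f^{-n}(A)|\le K|A|^\gamma$ for all $n$ and all Borel sets $A$ \cite{NvS,BRSS}. Consequently $\mu(A)\le C|A|^\gamma$.
\item[(P2)] Every interval of monotonicity of $g^n$ has length at most $K\lambda^{-n}$ \cite{NS,RL}.
\item[(P3)] $\|\PP^n(\psi\varrho)-\varrho\int\psi\,d\mu\|_{L^1}\le K\lambda^{-n}\|\psi\|_{\rm Lip}$ for Lipschitz $\psi$. This is exponential decay of correlations \cite{KN,NS,RL}.
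\end{itemize}

\begin{lemma}\label{phase}
After increasing $K$ and decreasing $\lambda>1$, the following hold.
\begin{enumerate}
\item $\|\PP^n1_A-|A|\varrho\|_{L^1}\le K\lambda^{-n}$ for every interval $A\subset X$.
\item The limit $\varrho_f(0)$ exists, is positive and finite, and
$$|\mu(-r,r)-2\pi\varrho_f(0)r|\le Kr^{3/2}.$$
\item If $1/K\ge u_0\ge u_1\ge\dots\ge u_N>0$, then the variance of $\sum_n1_{(-u_n,u_n)}\circ g^n$ with respect to $\mu$ is at most $K\sum u_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first approximate $\varrho$ by piecewise convex functions, using an observation that goes back to \cite{Mi}. The function $\PP^n1$ is the sum of $|D\psi|$ over the inverse branches $\psi$ of $g^n$. Each term is convex on its domain, because $|D\psi|^{-1/2}$ is concave.

Given $k$, discard the intervals of monotonicity of $g^n$ that meet $\partial X$ or have an endpoint $z$ with $g^{n-j}(z)=0$ for some $j>k$. By (P2), $g^{n-j}$ maps an interval of the second kind into the $K\lambda^{-j}$-neighborhood of $0$. By (P1), the discarded length is at most $C\lambda^{-\gamma k}+2K\lambda^{-n}$. The sum of the remaining terms is convex on each component of $X\setminus\{g(0),\dots,g^k(0)\}$.

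The Ces\`aro averages of $\PP^n1/|X|$ are uniformly integrable by (P1), and converge weakly to $\varrho$. Passing to a subsequence, we obtain a function $\phi_k$, convex on each of those components, with
\begin{equation}\label{convex}
0\le\phi_k\le\varrho,\qquad\|\varrho-\phi_k\|_{L^1}\le C\lambda^{-\gamma k}.
\end{equation}
In particular $\varrho$ is bounded below on some interval. By topological exactness, $\varrho\ge c$ on $X$.

(1) The function $\psi=1_A/\max(\phi_n,c)$ is bounded, has variation $O(n)$, and satisfies $\|\psi\varrho-1_A\|_{L^1}\le C\lambda^{-\gamma n}$. Smooth it at scale $\lambda^{-n/2}$. By (P1) this changes it by an exponentially small amount in $L^1(\mu)$, and the Lipschitz norm becomes $O(\lambda^{n/2})$. Now (P3) gives (1). The same smoothing applied to $1_A$ gives
\begin{equation}\label{mix}
|\mu(A\cap g^{-n}Y)-\mu(A)\mu(Y)|\le K\lambda^{-n}
\end{equation}
for intervals $A$ and Borel sets $Y$, with new constants.

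(2) Let $r$ be small, and choose $k\le C\log(1/r)$ so that the error in \eqref{convex} is at most $r^2$. By SE, $\phi_k$ is convex on $(-r^{1/8},r^{1/8})$. It is non-negative with integral at most $1$, so its Lipschitz constant on $(-r,r)$ is $O(r^{-1/4})$. Hence the average of $\varrho$ over $(-r',r')$ equals $\phi_k(0)+O(r^{3/4})$ for $r/2\le r'\le r$. Summing over dyadic scales gives (2). It also shows that $\phi_k\le C$ on $(-r,r)$, so that
\begin{equation}\label{local}
\mu(Y)\le C|Y|+r^2\qquad\text{for }Y\subset(-r,r).
\end{equation}

(3) Let $r$ be small, $U=(-r,r)$ and $J=f(U)$. Let $m$ be minimal with $|D_m||J|\ge r^{\gamma/2}$. By CE, $m\le C\log(1/r)$. By SE, $|c_i|\ge r^{\gamma/4}$ for $0<i\le m$. Hence $f^{m-1}|J$ has bounded distortion, and $f^i(U)\cap U=\emptyset$ for $0<i<m$.

For $i\ge m$, let $Y=U\cap f^{-i}(U)$. By (P1), $|f(Y)|/|J|\le Cr^{\gamma/2}$. So $|Y|\le Cr^{1+\gamma/(2\ell)}$, and \eqref{local} gives
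$$\mu(U\cap g^{-j}U)\le Cr^{1+\gamma/(2\ell)}\qquad\text{for all }j\ge1.$$
Take $r=u_n$. Use this bound for the covariance of the terms $n$ and $n+j$ when $j\le C\log(1/u_n)$, and use \eqref{mix} for larger $j$. Those covariances add up to at most $Cu_n$.
\end{proof}

We need one more estimate. For every $\e>0$ there is $C$ such that
\begin{equation}\label{slow}
|c_m|\ge C^{-1}e^{-\e m},\qquad|D_n|\le Ce^{\e m}|D_m|\qquad(1\le n\le m).
\end{equation}
The first inequality is SE. For the second, pull back the $e^{-\e m}$-neighborhood of $c_m$ along the critical orbit. By (P1) each pullback has length at most $Ce^{-\gamma\e m}$. For large $m$ this is much smaller than $|c_i|/m$ for all $0<i\le m$. So the pullback to $c_n$ is diffeomorphic with bounded distortion, and $|D_m/D_n|\ge ce^{-\e m}$.

\subsection{Shadowing}\label{shadow}

Write $c_n(t)=f_t^n(0)$. We have $\partial_tc_n=D_n\sum_{j<n}v(c_j)/D_{j+1}$, which tends to infinity in absolute value at a transverse CE parameter. Suppose that a relation $c_i(t)=c_j(t)$, $i\neq j$, holds on a set accumulating at such a parameter. Then $\partial_tc_n$ would be eventually periodic there, a contradiction. So only countably many of the parameters in Theorem \ref{khin} have a preperiodic critical point, and we discard them.

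For the other parameters, $g^{-1}(\partial X)=\{0,c_\pi\}$. Hence, for large multiples $m$ of $\pi$,
\begin{equation}\label{inside}
\dist(c_m,\partial X)\ge c\min(|c_{m-\pi}|,|c_{m-2\pi}|)^\ell.
\end{equation}

After a countable decomposition, it suffices to treat a set $E$ with the following uniformity. It stays away from the ends of the parameter interval, and $\pi$ is constant on it. All constants above which do not involve $\e$ are uniform on it. Finally, $|D_n|\ge K^{-1}\lambda^n$, $|\nu_f(v)|\ge K^{-1}$ and $c_1\le1-K^{-1}$ on $E$. Fix $\Lambda>\max(e,\lambda,\sup|Df_t|)$.

We will choose small numbers in the order
$$\beta\gg\chi\gg\alpha\gg\e,$$
where $\beta$ depends only on $\lambda$ and $\Lambda$, and $\chi$ is arbitrarily small. Once they are chosen we decompose $E$ again. We may thus assume that \eqref{slow} is uniform on $E$, and that $\varrho_f(0)$ varies on $E$ by a factor at most $1+\chi$.

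\begin{lemma}\label{shadowing}
Let $m$ be a large multiple of $\pi$, let $t_0\in E$, and let $f=f_{t_0}$. Let $\omega\ni t_0$ be an interval with $|\omega||D_m|\le e^{-\alpha m}$. For $t\in\omega$ put $y(t)=c_1+(t-t_0)\nu_f(v)$. Then:
\begin{enumerate}
\item $|c_n(t)-c_n|\le e^{-\alpha m/2}$ for $n\le m$;
\item $|c_n(t)-f^{n-1}(y(t))|\le e^{-\beta m}$ for $m\le n\le(1+\beta)m$;
\item suppose also that $|\omega||D_m|\ge e^{-\alpha m}/2$, and let $n\ge(1+\chi/2)m$ be a multiple of $\pi$. If $t$ is uniformly distributed in $\omega$, then the law of $f^{n-1}(y(t))$ is within $Ce^{-\alpha m/2}$ of $\mu$ in total variation.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the $C|\omega|$-neighborhood of $c_1$, for a large $C$. By \eqref{slow},
$$\sum_{0<i<m}|D_i||Z|/|c_i|\le e^{-2\alpha m/3}.$$
The usual distortion estimate shows that $f^{m-1}|Z$ is a diffeomorphism, and that for $n\le m$,
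\begin{equation}\label{dist}
|Df^{n-1}/D_n-1|\le\min(e^{-\alpha m/2},C\Lambda^{2n}|\omega|)\quad\text{on }Z.
\end{equation}

As in Lemma \ref{compose}, define $z_1,\dots,z_m\in Z$ inductively by $f^{n-1}(z_n)=c_n(t)$, and put $z_0=c_1$. We have $f_t=f+(t-t_0)v+O(|\omega|^2)$ with $v$ Lipschitz. So \eqref{dist} gives
$$z_{n+1}-z_n=(t-t_0)\frac{v(c_n)}{D_{n+1}}+O\big(|\omega|\lambda^{-n}\min(1,\Lambda^{2n}|\omega|)\big).$$
The increments add up to $O(|\omega|)$, so the points do stay in $Z$. With \eqref{slow}, this proves (1).

Summing the increments also gives
$$|z_m-y(t)|\le C|\omega|(|\omega|^{\beta_0}+\lambda^{-m}),\qquad\beta_0=\frac{\log\lambda}{2\log\Lambda}.$$
As $|\omega|\le|D_m|^{-1}\le K\lambda^{-m}$, we get $|c_m(t)-f^{m-1}(y(t))|\le C\lambda^{-\beta_0m}$. Each further iterate multiplies the error by at most $\Lambda$ and adds $O(|\omega|)$. This gives (2) for small $\beta$, independent of $\alpha$.

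For (3), the interval $A=f^{m-1}(y(\omega))$ contains $c_m$ and has length comparable to $e^{-\alpha m}$. It lies in $X$ by \eqref{slow} and \eqref{inside}. By \eqref{dist}, the law of $f^{m-1}(y(t))$ is within $Ce^{-\alpha m/2}$ of the uniform law on $A$. By Lemma \ref{phase}(1), the image of the uniform law under $f^{n-m}$ is within $Ce^{\alpha m}\lambda^{-\chi m/(2\pi)}$ of $\mu$. This is small enough because $\alpha\ll\chi$.
\end{proof}

\subsection{Proof of Theorem \ref{khin}}

Since $r_n\to0$, only multiples of $\pi$ matter for large $n$. Put $m_j=\pi\lfloor(1+\chi)^j\rfloor$. Only large $j$ are considered below.

Let $\QQ_j$ be the collection of maximal dyadic intervals $\omega$ for which some $t_\omega\in E\cap\omega$ satisfies
$$|\omega||D_{m_j}(t_\omega)|\le e^{-\alpha m_j}.$$
Fix such a $t_\omega$ for each $\omega$. These intervals are disjoint and cover $E$. By maximality, the extra hypothesis in Lemma \ref{shadowing}(3) holds for them. By \eqref{slow} and $\e\ll\alpha\chi$, each element of $\QQ_{j+1}$ lies in an element of $\QQ_j$.

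Let $\mathcal F_j$ be the $\sigma$-algebra generated by $\QQ_j$ and the Borel subsets of the complement of $\bigcup\QQ_j$. These form a filtration. Define
$$N_j(t)=\#\{m_{j+1}\le n<m_{j+2}:\ \pi\mid n,\ |c_n(t)|<r_n\},\qquad R_j=\sum_{m_{j+1}\le n<m_{j+2}}r_n.$$
Let $\tilde N_j$ equal $N_j(t_{\omega'})$ on each $\omega'\in\QQ_{j+2}$, and $N_j$ elsewhere. It is $\mathcal F_{j+2}$-measurable.

Fix $\omega\in\QQ_j$, and apply Lemma \ref{shadowing} with $t_0=t_\omega$ and $m=m_j$. Note that $m_{j+2}\le(1+\beta)m_j$. Let $N_j^*$ be defined like $N_j$, with $f^{n-1}(y(t))$ in place of $c_n(t)$. Use part (2) of the lemma on $\omega$ and part (1) on the elements of $\QQ_{j+2}$. They show that $N_j=\tilde N_j=N_j^*$, unless $|f^{n-1}(y(t))|$ is within $2e^{-\alpha m_j/2}$ of $r_n$ for one of the relevant $n$. By part (3) and (P1), this event has probability in $\omega$ exponentially small in $m_j$.

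All the counts are at most $m_{j+2}$. So, up to exponentially small errors, the mean and variance of $\tilde N_j$ on $\omega$ equal those of the corresponding count for a $\mu$-distributed point under $f_{t_\omega}$. By Lemma \ref{phase},
\begin{align}
\mathbb E(\tilde N_j\mid\omega)&=(2\varrho_{f_{t_\omega}}(0)+o(1))\sum_{m_{j+1}\le n<m_{j+2},\ \pi\mid n}\pi r_n+O(e^{-cm_j}),\label{mean}\\
\operatorname{Var}(\tilde N_j\mid\omega)&\le CR_j+O(e^{-cm_j}).\label{var}
\end{align}
By the Borel-Cantelli lemma, almost every $t\in E$ has $N_j=\tilde N_j$ for all large $j$.

If $\sum r_n<\infty$, then \eqref{mean} shows that $\sum_j\int_{\bigcup\QQ_j}\tilde N_j<\infty$. So almost every $t\in E$ has only finitely many solutions.

Suppose $\sum r_n=\infty$. Put $Y_j=\tilde N_j-\mathbb E(\tilde N_j\mid\mathcal F_j)$ on $\bigcup\QQ_j$, and $Y_j=0$ elsewhere. The even and the odd $Y_j$ each form a martingale difference sequence. Let $\Sigma_j=\sum_{n<m_{j+2}}r_n$. By \eqref{var},
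$$\sum_j\Sigma_j^{-2}\int Y_j^2\le C\sum_jR_j\Sigma_j^{-2}+C<\infty.$$
The martingale convergence theorem and Kronecker's lemma give $\sum_{i\le j}Y_i=o(\Sigma_j)$ almost everywhere.

Since $r_n$ is non-increasing,
$$\sum_{n\le N,\ \pi\mid n}\pi r_n=\sum_{n\le N}r_n+O(1),\qquad R_j\le2\chi\Sigma_{j-1}.$$
The first relation and \eqref{mean} give the Khintchine asymptotics along $N=m_j$, up to a factor $1+O(\chi)$, for almost every $t\in E$. The second extends them to all $N$ with an error of the same order. Letting $\chi\to0$ along a sequence completes the proof.\qed

\section{Typical families}\label{end}

The sets to which Fubini's theorem is applied below are Borel. Indeed, they are defined by countably many conditions on periodic points and finite pieces of orbits.

\subsection{Proof of Theorem A}

We use the Main Theorem of \cite{GS}, which in our setting reads as follows.

\begin{thm}[Gao and Shen]\label{gaoshen}
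In a one-parameter admissible family, let $t_0$ be an interior parameter with only repelling periodic orbits. Assume that $f_{t_0}$ is summable and that the series \eqref{nu} for $v=\partial_tf_t|_{t=t_0}$ is not zero. Then $t_0$ is a density point of parameters which are CE and satisfy $\inf_nn^\theta|c_n|>0$ for every $\theta>1$.
\end{thm}

Consider first a one-parameter family. By Theorem \ref{summable}, almost every transverse parameter is summable. By Theorem \ref{gaoshen} and the Lebesgue density theorem, almost every such parameter is CE and SE. Theorem \ref{khin} then gives the Khintchine law.

With several parameters, apply this on lines parallel to the $i$-th axis to the set where $\nu_{f_p}(\partial f_p/\partial p_i)\ne0$, and use Fubini's theorem.\qed

\subsection{Proof of Theorem B}

Let $\mathcal B\subset\UU^r$ be the set where the trichotomy fails. Moving $a$ in the direction $x^{2n}$ moves $f_{[a]}$ in the direction $v_n=1-|x|^{\ell+2n}$. Even polynomials are $C^1$-dense among even $C^1$ functions. Hence the closed span of the $v_n$ for the norm $\|\cdot\|$ contains every even smooth function which is constant near $0$ and vanishes at $\pm1$.

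We cover $\mathcal B$ by countably many Borel sets, each meeting every line in some direction $x^{2n}$ in a null set. Let $a\in\mathcal B$ and $f=f_{[a]}$. There are three cases.

Suppose that all periodic orbits of $f$ are repelling. Then $f$ is finitely renormalizable. By \S\ref{trans} and Proposition \ref{functional}, $\nu_f(v_n)\ne0$ for some $n$. By Theorem A, the set of such $a\in\mathcal B$ is null on lines in the direction $x^{2n}$.

Suppose that $f$ has a point $z$ of period $m$ and multiplier $1$. Then $\partial_t(f+tv_n)^m(z)\ne0$ at $t=0$ for some $n$, as a bump function supported near one point of the orbit and its mirror image shows. Near such a point, the solutions of $f_t^m(z)=z$ on a line in this direction form a $C^1$ graph $t=t(z)$. The parameters with multiplier $1$ are its critical values, which form a null set by Sard's theorem.

Suppose finally that $f$ has an orbit of multiplier $-1$. The orbit persists under perturbation, and its multiplier has non-zero derivative in some direction $v_n$. To see this, perturb by a function which vanishes on the orbit and has non-zero derivative at exactly one of its points. Such parameters are countable on each line in that direction.

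Integrating first in $\xi_n$, we see that $\mathfrak m$ vanishes on every translate of each of these sets. So $\mathcal B$ is shy. Given a family $a_p$, we have $\mathfrak m\{a:a_p+a\in\mathcal B\}=0$ for every $p$. Fubini's theorem gives the last assertions.\qed

\subsection{Proof of Theorem C}

We use three results of \cite{AM2}.
\begin{itemize}
\item In a non-trivial analytic family, almost every non-regular parameter is CE, SE and transverse (Theorem A and Lemma 5.6 there).
\item Non-trivial analytic families are dense among $C^r$ families (Lemma 4.3 there).
\item In a residual set of $C^r$ families, almost every non-regular parameter is CE and SE (Theorem C there).
\end{itemize}

For a $C^r$ family $F$ and $j\ge1$, let $Z_j(F)$ be the set of non-transverse parameters with $|D_n|\ge j^{-1}(1+1/j)^n$ for all $n$. The series \eqref{nu} converges uniformly under this bound. So the condition $p\in Z_j(F)$ is closed in $(F,p)$, and $F\mapsto|Z_j(F)|$ is upper semicontinuous. This function vanishes on the dense set of non-trivial analytic families. It therefore vanishes on a residual set.

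Intersecting these residual sets, we find that in generic $C^r$ families almost every non-regular parameter is CE, SE and transverse. This residual set does not depend on the rate. In both the generic and the analytic case, Theorem \ref{khin} on coordinate lines and Fubini's theorem give the Khintchine law.\qed

\end{document}
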